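\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bL}{\mathbf L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Joyce's flow near nodal special Lagrangians]{Uniqueness and convergence of Joyce's flow through singularities near nodal special Lagrangians}
\author{Claude}
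\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Joyce conjectured that Lagrangian mean curvature flow has a unique continuation through singularities, in which necks pinch and reopen as dictated by a bounding cochain, and that it converges to a Harder--Narasimhan decomposition. We construct this flow, and prove its uniqueness and convergence, near any compact special Lagrangian with transverse double points in a Calabi--Yau manifold of dimension $n\ge2$. No symmetry or genericity is assumed, and the intersection graph is arbitrary. The main new tool is a comparison principle which holds across all changes of topology. It shows that the flow is a contraction, and that its limit depends only on a conserved cohomology class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Thomas \cite{Tho} and Thomas--Yau \cite{TY} proposed that a stable Lagrangian in a Calabi--Yau manifold can be deformed to a special Lagrangian, and that mean curvature flow should perform the deformation. Singularities cannot be avoided \cite{Nev2}, and Joyce \cite[Conjecture 3.34]{Joy} recast the proposal as a flow through singularities. His conjecture makes three assertions about a Lagrangian with a bounding cochain. A flow preserving the corresponding object of the Fukaya category exists for all time. This flow is unique. It converges to special Lagrangians representing the Harder--Narasimhan factors of the object.

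The cochain is needed to make the flow deterministic. When a neck pinches it leaves a double point, and from a double point the flow can often continue in two ways: as an immersion, or by opening a new neck. Joyce attaches to the double point a number $c\ge0$, the valuation of the cochain. It starts at zero and evolves by the difference of the Lagrangian angles of the two sheets, and the neck must be reopened when $c$ would otherwise become negative \cite[\S\S3.4--3.5]{Joy}.

Lotay--Oliveira \cite{LO1,LO2} studied circle-invariant Lagrangians in Gibbons--Hawking spaces, where the flow reduces to a flow of planar curves. In the almost calibrated case they continued it through neck pinches and proved convergence to a chain of special Lagrangian spheres; necks are not reopened in their flow. Without symmetry, the work known to us treats one singular event at a time. Neck pinches of surfaces are analysed by Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} and Sz\'ekelyhidi \cite{Sze}, and Lawlor necks are found as blow-ups in higher dimensions in \cite{LSz,CQZ}. Short-time neck openings are constructed by Begley--Moore \cite{BM} and Ghosh \cite{Gho}. For infinite-time pinches see \cite{STW,LT}, and for convergent smooth flows in K3 surfaces see \cite{OF}.

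Two difficulties separate these results from the conjecture. Nothing prevents a neck from pinching and reopening infinitely often in finite time. Also, no principle has been available for comparing two flows whose necks pinch and open at different times. When the neck is non-separating these points cannot be bypassed by choosing convenient surgery times, because that changes the object.

\subsection{Main results}

Let $\Sigma$ be a compact special Lagrangian with transverse double points in a Calabi--Yau $n$-fold, $n\ge2$. We work with all nearby Calabi--Yau structures, and with all Lagrangians obtained from $\Sigma$ by replacing some double points by small necks and then perturbing. Such a Lagrangian is \emph{$\eta$-standard} if it is $\eta$-close to this model in a scale-invariant norm. There is no lower bound on the sizes of the necks and no relation between them.

A \emph{brane} $\bL=(L,c)$ is a standard Lagrangian with a valuation $c_e\ge0$ at each remaining double point. It has a \emph{class} in $H^1(\Sigma;\R)$, which extends the flux invariant of Hamiltonian isotopy. A \emph{Joyce flow} is a continuous family of branes which moves by mean curvature and obeys the rule above. We impose nothing about how or when its singularities occur. Precise definitions are in Section \ref{sec:branes}.

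\begin{theorem}[Existence and uniqueness]\label{thm:A}
For every small $\eta>0$ there is $\delta>0$ with the following property. For any Calabi--Yau structure $\delta$-close to the given one, and any smoothly immersed $\delta$-standard brane $\bL$:
\begin{enumerate}
\item[(a)] there is a Joyce flow $\{\bL_t\}_{t\ge0}$ starting at $\bL$, and it is $\eta$-standard for all $t$;
\item[(b)] it is the only Joyce flow starting at $\bL$;
\item[(c)] for any Joyce flow $\bL'_t$ of the same class, the quantity $\dist(\bL_t,\bL'_t)$ of Definition \ref{def:d} is non-increasing.
\end{enumerate}
\end{theorem}

The components and double points of $\Sigma$ are the vertices and arrows of a quiver, which may have loops and oriented cycles. The periods of the holomorphic volume form define a stability condition on it. Let $V_1,\dots,V_m$ be the vertex sets of the Harder--Narasimhan factors of a representation which is one-dimensional at each vertex and nonzero on each arrow.

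\begin{theorem}[Decomposition into special Lagrangians]\label{thm:B}
The flow of Theorem \ref{thm:A} has the following properties.
\begin{enumerate}
\item[(a)] As $t\to\infty$, $L_t$ converges to $L_1^\infty+\dots+L_m^\infty$, as currents and smoothly away from the double points of the limit. Here $L_k^\infty$ is a compact immersed special Lagrangian, homologous to the sum of the components of $\Sigma$ in $V_k$, and the phases are strictly decreasing in $k$.
\item[(b)] The limit depends only on the class of $\bL$.
\item[(c)] If the quiver is stable, the valuations stay bounded and the limit supports a brane of the same class as $\bL$.
\end{enumerate}
\end{theorem}

Sz\'ekelyhidi \cite{Sze} constructed Lagrangians which are Hamiltonian isotopic to a special Lagrangian but pinch a neck. He asked whether the flow returns to the special Lagrangian once the neck is reopened. For the initial data considered here the answer is yes.

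\begin{corollary}\label{cor:C}
Suppose $\bL$ has the same class as a standard brane supported on a special Lagrangian $L_*$. Then $L_t\to L_*$. If $L_*$ is embedded, then $L_t$ is embedded for large $t$ and the convergence is smooth.
\end{corollary}

\begin{remark}
One may take for $\Sigma$ a chain of spheres over collinear points in a Gibbons--Hawking space. This gives a version of the main theorem of \cite{LO2} for nearly collinear points, with no symmetry assumption on the Lagrangian. One may also take any connected reduced nodal curve in a K3 surface, after hyperk\"ahler rotation. In dimension three every transverse double point of a special Lagrangian is allowed. An example with a cycle is the union of the real locus of the Fermat quintic and its image under $\diag(1,1,\xi,\xi^2,\xi^2)$, $\xi=e^{2\pi i/5}$.
\end{remark}

\begin{remark}
The results are local near $\Sigma$, and do not cover components of higher multiplicity. We do not prove that the singular times are discrete. We also use no Floer theory: the class and the quiver are elementary substitutes for the object of the Fukaya category and its subobjects.
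\end{remark}

The proofs rest on three ideas. First, in a suitable projection a neck is a pair of graphs joined along a fold, and a double point with a valuation is a pair of graphs separated by a gap of size $c$. A mountain-pass construction then compares any two branes, whatever their topology. The resulting number is modelled on Viterbo's spectral invariants \cite{Vit}. It is monotone for the reason behind the Thomas--Yau uniqueness theorem \cite{TY}, namely an inequality between angles at intersection points of degree zero; see \cite{HKKP} for a general categorical framework for such flows.

Second, we show that the two planes of a neck cannot rotate across scales, however often the neck pinches and reopens. Such estimates go back to Allard--Almgren \cite{AA} and, for this flow, to \cite{LSS,LSz}. Ours comes from an explicit almost conserved integral.

Third, we construct flows which violate Joyce's rule by an arbitrarily small total amount, and pass to the limit.

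\section{Nodal special Lagrangians and branes}\label{sec:branes}

Let $(X,\omega,J_0,\Omega_0)$ be a Calabi--Yau $n$-fold, not necessarily compact or complete. The angle of an oriented Lagrangian is defined by $\Omega|_L=e^{i\theta}\mathrm{vol}_L$. Then $H=J\nabla\theta$, and $\partial_t\theta=\Delta\theta$ along mean curvature flow, where $\Delta=\operatorname{div}\nabla$.

\subsection{Nodal special Lagrangians}

Let $\widetilde\Sigma\to X$ be a compact special Lagrangian immersion of phase $0$ with connected image $\Sigma$, whose self-intersections are transverse double points. We assume that each double point $e$ has degree one. This means that, in a unitary frame with $\Omega_0=i\,dz_1\wedge\dots\wedge dz_n$, the two tangent planes are
\[
P_e^\pm=\diag(e^{\pm i\beta_k/2})\,\R^n,\qquad \beta_k\in(0,\pi),\qquad \textstyle\sum_k\beta_k=\pi .
\]
For $n=3$ exactly one labelling of the sheets by $\pm$ has this form. For $n=2$ both do, and we fix one. Any other transverse double points can be left unmarked and ignored, by pulling the structure back to the plumbing of $\widetilde\Sigma$ along the marked ones.

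The quiver has as vertex set $V$ the set of components $\Sigma_v$ of $\widetilde\Sigma$. Each double point $e$ is an arrow from the component $e^-$ containing its $-$ sheet to the component $e^+$ containing its $+$ sheet.

After scaling up the metric, choose a large Darboux chart $z=x+iy$ at each $e$, in which the metric is $C^2$-close to the Euclidean one and
\[
\Sigma=P_e^+\cup P_e^-,\qquad P_e^\pm=\{y=\pm Q_ex\},\qquad Q_e=\diag(\tan(\beta_k/2)).
\]
Choose a Weinstein neighbourhood of $\widetilde\Sigma$ whose fibres in these charts are $x=\mathrm{const}$. Put $D=\{|x|\le2\}$, and let $\Sigma^\circ$ be $\widetilde\Sigma$ with the discs $\{|x|<1\}$ removed.

We keep $\omega$ fixed. A Calabi--Yau structure $(J,\Omega)$ is \emph{$\delta$-close} if it is within $\delta$ of $(J_0,\Omega_0)$ in a fixed metric for the $C^\infty$ topology near $\Sigma$. By Moser's argument this includes small variations of $\omega$ whose class vanishes on $\Sigma$.

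\subsection{Necks}

Given $a_1,\dots,a_n>0$ and $\alpha\ge0$, put
\[
p(s)=\frac{e^{\alpha s^2}\prod_k(1+a_ks^2)-1}{s^2},\qquad
\psi_k(s)=\int_0^s\frac{a_k\,d\sigma}{(1+a_k\sigma^2)\sqrt{p(\sigma)}},\qquad
w_k=e^{i\psi_k}\sqrt{a_k^{-1}+s^2}.
\]
The set $\{(w_1(s)\xi_1,\dots,w_n(s)\xi_n):s\in\R,\ \xi\in S^{n-1}\}$ is an exact Lagrangian asymptotic to the planes $\diag(e^{\pm i\beta_k/2})\R^n$, where $\beta_k=2\psi_k(\infty)$. Scaling $(a,\alpha)$ dilates it.

For $\alpha=0$ it is a special Lagrangian, the Lawlor neck \cite{Law}. Each $\beta$ with $\sum\beta_k=\pi$ arises from exactly one $a$ up to scale. We fix such a neck $N_e$ for each $e$.

For $\alpha>0$ it is a self-expander, whose ends converge exponentially to the planes. The angles which arise are exactly those with $\sum\beta_k<\pi$ \cite[Theorems C and D]{JLT}. This inequality says that the Lagrangian angles of the planes satisfy $\theta^->\theta^+$.

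\begin{lemma}\label{lem:exp}
If $\beta$ tends to the angles of $N_e$, with $\sum\beta_k<\pi$, then suitable dilates of the expanders converge to $N_e$, uniformly in every scale-invariant $C^k$ norm.
\end{lemma}

\begin{proof}
Normalise $\alpha+\sum a_k=1$. Then $p\ge1$, so $\beta_k\le\pi\sqrt{a_k}$ and the $a_k$ are bounded below. Any limit of the parameters has $\sum\beta_k=\pi$, hence has $\alpha=0$ and describes a dilate of $N_e$. For $j\ge1$ and large $|s|$ we have $|s^j\partial_s^j\psi_k|\le C_j|s|^{-n}$ uniformly, which gives the claim.
\end{proof}

We use the following classification.

\begin{theorem}[{\cite[Theorem 1.1 and Remark 1.3]{IJO}}]\label{thm:IJO}
A connected, properly embedded, exact special Lagrangian in $\C^n$ with tangent cone $P_e^+\cup P_e^-$ at infinity, of multiplicity one, is a translate of a Lawlor neck asymptotic to these planes.
\end{theorem}

The rate of convergence assumed in \cite{IJO} follows from \cite{AA}. For $n\ge3$ these Lawlor necks are the dilates of $N_e$. For $n=2$ there is a second family, given by the opposite labelling.

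\subsection{Standard Lagrangians and their fronts}

We write $0\cdot N_e=P_e^+\cup P_e^-$.

\begin{definition}\label{def:std}
A Lagrangian $L$ near $\Sigma$ is \emph{$\eta$-standard} if for each $e$ there are a \emph{centre} $|z_e|\le\eta$ and a \emph{scale} $\ell_e\in[0,\eta]$ such that the following hold for all $0\le k\le1/\eta$.
\begin{enumerate}
\item[(i)] Over $\Sigma^\circ$, $L$ is the graph of a closed $1$-form of $C^k$ norm at most $\eta$.
\item[(ii)] Over $D$, $L$ is the normal graph over $z_e+\ell_eN_e$ of a section $\nu$ with $\varrho^{k-1}|\nabla^k\nu|\le\eta$, where $\varrho=\ell_e+|z-z_e|$.
\item[(iii)] If $\ell_e>0$, the form $y\cdot dx$ is exact on this graph. (This is automatic for $n\ge3$.)
\end{enumerate}
The arrow $e$ is \emph{open} if $\ell_e>0$. Otherwise it is \emph{closed}, and $z_e$ is a \emph{node} of $L$. We require $L$ to be smooth away from its nodes.
\end{definition}

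We fix a small $\eta_0$, depending only on $\Sigma\subset X$, and \emph{standard} means $\eta_0$-standard. It is chosen so that Sections \ref{sec:branes} and \ref{sec:comp} also apply to $2\eta_0$-standard Lagrangians. The scale $\ell_e$ is determined by $L$ up to a factor close to $1$, and the centre up to a small multiple of $\ell_e$. We set $\varrho=1$ outside the charts. Standard Lagrangians have bounded area ratios and small angle, and satisfy $|A|\le C/\varrho$.

\begin{lemma}\label{lem:front}
Over $D$, a standard Lagrangian is the union of two graphs $y=\nabla f^\pm$, where $f^\pm$ are $C^1$ functions on a closed set $U\subset D$.
\begin{enumerate}
\item[(a)] If $e$ is closed, then $U=D$, and $f^+-f^-$ has its unique minimum under the node.
\item[(b)] If $e$ is open, then $U$ is $D$ minus a small open topological ball. The graphs meet along a fold over the boundary of this ball, which we call the \emph{edge}. We can normalise $f^\pm$ so that $f^+-f^-$ vanishes on the edge, together with its gradient, and is positive elsewhere.
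\end{enumerate}
\end{lemma}

\begin{proof}
On $N_e$ we have $w_k'=e^{i\psi_k}(s+ip^{-1/2})/|w_k|$, and constancy of the angle reads $\sum\psi_k=\arctan(s\sqrt p)$. For $s>0$ this gives $\tan\psi_k<s\sqrt p$, so $\Re w_k$ is strictly increasing. It is even, and its minimum at $s=0$ is nondegenerate because $a_k<p(0)$.

Thus each half of $N_e$ projects diffeomorphically onto the exterior of an ellipsoid, with a fold along $s=0$. The difference of the $y$-coordinates of the two halves has positive radial component, comparable to $|s|$. These properties are stable under perturbations which are small in the weighted $C^2$ norm. So $f^+-f^-$ increases along rays from the centre, and the same is true in the closed case. Condition (iii) makes $f^\pm$ single-valued.
\end{proof}

We call $(f^-,f^+)$ the \emph{front} and $f^+-f^-$ its \emph{width}.

Let $\Theta_z(M)$ be the angle, at the point $z$, of the graph of a symmetric matrix $M$. We orient the graph by projection to the base and choose $\Theta$ continuously. A linear symplectic change of coordinates preserving the fibre makes $J_z$ standard. Hence $\Theta_z(M)$ is a constant plus the sum of the arctangents of the eigenvalues of $T^{\top}MT+B$, for some invertible $T$ and symmetric $B$. By interlacing of eigenvalues,
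\begin{equation}\label{eq:maslov}
\begin{aligned}
&\Theta_z(M)\le\Theta_z(M')&&\text{if }M\le M',\\
&\Theta_z(M)<\Theta_z(M')+\pi&&\text{if $M-M'$ has at most one positive eigenvalue.}
\end{aligned}
\end{equation}
Since $\sum\beta_k=\pi$, we can normalise $\Theta$ so that every standard Lagrangian satisfies
\begin{equation}\label{eq:sheets}
\theta=\Theta(D^2f^-)\ \text{ on the $-$ sheet},\qquad \theta=\Theta(D^2f^+)-\pi\ \text{ on the $+$ sheet}.
\end{equation}

\subsection{Branes and Joyce flows}

\begin{definition}
A \emph{brane} $\bL=(L,c)$ is a standard Lagrangian with \emph{valuations} $c_e\ge0$, where $c_e=0$ if $e$ is open. For closed $e$ we normalise the front so that its width at the node is $c_e$. A node with $c_e=0$ is \emph{critical}.
\end{definition}

The front is now determined up to adding one constant to both $f^\pm$. The functions $u=f^\pm\mp\frac12\langle Q_ex,x\rangle$ are local primitives of the $1$-form in Definition \ref{def:std}(i). Continuing them gives a multivalued \emph{potential} $u$, whose monodromy is the \emph{class} of $\bL$ in $H^1(\Sigma;\R)$. Hamiltonian isotopies through branes preserve the class.

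\begin{definition}
A \emph{Joyce flow} is a family of branes $(L_t,c(t))$, with $L_t$ continuous in the Hausdorff distance and $c(t)$ continuous, such that:
\begin{enumerate}
\item[(i)] for $t>0$ and away from the critical nodes, $L_t$ is a smooth mean curvature flow;
\item[(ii)] the potentials can be chosen continuously in $t$ so that $\partial_tu=\theta$ wherever $L_t$ is a smooth graph.
\end{enumerate}
\end{definition}

Mean curvature flow always satisfies $\partial_t\,du=d\theta$, so (ii) only ties together the constants on the two sheets at a node. It says that the class is constant and that
\[
\frac{dc_e}{dt}=\theta^+-\theta^-\qquad\text{while $c_e>0$,}
\]
where $\theta^\pm$ are the angles of the sheets at the node. This is Joyce's rule. The width, extended by zero outside $U$, is continuous in $(x,t)$.

\subsection{Stability}

For $\emptyset\ne S\subset V$ put $Z(S)=\sum_{v\in S}\int_{\Sigma_v}\Omega$ and $\phi(S)=\arg Z(S)$, which is close to $0$. A subset $S\subset V'\subset V$ is \emph{saturated in $V'$} if no arrow runs from $S$ to $V'\setminus S$. These subsets are the subrepresentations. We call $V'$ \emph{semistable} if $\phi(S)\le\phi(V')$ for all nonempty proper saturated $S$, and \emph{stable} if the inequalities are strict.

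The \emph{Harder--Narasimhan factors} form the unique partition of $V$ into semistable sets $V_1,\dots,V_m$ of strictly decreasing phase such that each $V_1\cup\dots\cup V_k$ is saturated in $V$ (see \cite[\S2]{Bri}).

\begin{lemma}[Balancing]\label{lem:bal}
Let $L$ be standard and let $V'\subset V$. Suppose no open arrow joins $V'$ to its complement, and that the part of $L$ over $V'$ has constant angle $\phi$. Then this part is smoothly immersed, and there are numbers $\epsilon_e>0$ such that for all $S\subset V'$
\[
\Im\big(e^{-i\phi}Z(S)\big)=\sum_{e\text{ open, leaving }S}\epsilon_e-\sum_{e\text{ open, entering }S}\epsilon_e .
\]
\end{lemma}

\begin{proof}
At a node, each sheet is a graph with small Lipschitz constant which is minimal away from a point. It is therefore stationary, and smooth by Allard's theorem.

Cut $L$ along the waists of its necks. The waist at $e$ bounds a disc close to a solid ellipsoid in $z_e+\R^n$, on which $\Omega$ is close to $i\,\mathrm{vol}$. Let $\epsilon_e>0$ be the integral of $\Im(e^{-i\phi}\Omega)$ over this disc. The part of $L$ over $S$ becomes a cycle homologous to $\sum_{v\in S}\Sigma_v$ when we add the discs at arrows leaving $S$ and subtract those at arrows entering $S$.
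\end{proof}

\section{A comparison principle}\label{sec:comp}

\subsection{The distance between two branes}

Let $\bL,\bL'$ have the same class. Choose potentials whose difference $w=u-u'$ is single-valued. In the chart at $e$ let the fronts be $f^\pm$ on $U$ and $g^\pm$ on $U'$. On $U\cap U'$ put
\[
G=f^+-g^-,\qquad \mu=\min(f^+-f^-,\ g^+-g^-),\qquad
\Phi=G-\mu=\max(f^+-g^+,\ f^--g^-).
\]
A point is \emph{$\lambda$-accessible} if it can be joined to $\partial D$ by a path in $U\cap U'$ on which $G>\lambda$.

\begin{definition}\label{def:d}
Let $d_e$ be the supremum of those $\lambda$ for which some $\lambda$-accessible point has $\Phi>\lambda$. Set
\[
d(\bL,\bL')=\max\Big(\max_{\Sigma^\circ}w,\ \max_ed_e\Big),\qquad
\dist(\bL,\bL')=d(\bL,\bL')+d(\bL',\bL).
\]
\end{definition}

The quantity $\dist$ does not depend on the choice of potentials. The oscillation of $\Phi$ is $O(\eta_0)$, whereas $\mu$ has a fixed positive lower bound for $|x|\ge\frac12$. Hence
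\begin{equation}\label{eq:ann}
\Phi\le d_e<G\qquad\text{on }\{\tfrac12\le|x|\le2\}.
\end{equation}

\begin{lemma}\label{lem:dbasic}\leavevmode
\begin{enumerate}
\item[(a)] We have $\dist(\bL,\bL')\ge0$, with equality if and only if $\bL=\bL'$.
\item[(b)] Let $\bL_t,\bL'_t$ be continuous families whose potentials satisfy $|\partial_tu|,|\partial_tu'|\le\kappa$ over $\Sigma^\circ$ and wherever their widths are positive. Then $d(\bL_t,\bL_t')$ is $5\kappa$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $\dist\ge\operatorname{osc}w$ and $d(\bL,\bL)=0$. If $\dist=0$, normalise so that both terms vanish. Then $w=0$ on $\Sigma^\circ$.

Consider the points of the connected set $\{f^+>f^-\}$ which can be joined to $\partial D$, within this set, through points where $f^\pm=g^\pm$. Near such a point $f^+-g^-$ and $g^+-f^-$ are positive, so the inequalities $d\le0$ give $f^\pm\le g^\pm$ and $g^\pm\le f^\pm$ there. The set of these points is thus open and closed, and the fronts agree.

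(b) Let $|t-t'|$ be small, $\kappa'=\kappa|t-t'|$, and $\lambda<d_e(t)$. Take a path at time $t$ as in the definition of $d_e$. Stop it at the first point where $\mu=3\kappa'$, if there is one. At the new endpoint $\Phi>\lambda-3\kappa'$. Between $t$ and $t'$ the widths, $G$ and $\Phi$ change by at most $2\kappa'$ along the shortened path. So it stays in both domains, and $d_e(t')\ge\lambda-5\kappa'$.
\end{proof}

We say that $L,L'$ are in \emph{general position} if, over each disc $\{|x|\le1\}$, they meet transversely and no intersection point is a node or lies on a fold.

\begin{lemma}\label{lem:index}\leavevmode
\begin{enumerate}
\item[(a)] If $d=\max_{\Sigma^\circ}w$, then each maximum point is a local maximum of $w$ in $\widetilde\Sigma$.
\item[(b)] Suppose $d>\max_{\Sigma^\circ}w$ and that $L,L'$ are in general position. Then $d$ is the value, at a nondegenerate critical point in some $\{|x|<1\}$, either of $f^\pm-g^\pm$ at a local maximum, or of $G$ at a point where its Hessian has exactly one positive eigenvalue.
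\end{enumerate}
In both cases $\theta\le\theta'$ at the corresponding point of $L\cap L'$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:ann}, and the last assertion from \eqref{eq:maslov} and \eqref{eq:sheets}. For (b) let $\lambda=d=d_e$, and let $W$ be the set of $\lambda$-accessible points. Then $\Phi\le\lambda$ on $W$. For $|x|\ge1$ we have $\Phi<\lambda<G$.

Suppose first that $\Phi(x_0)=\lambda$ for some $x_0\in\overline W$. If $\mu(x_0)>0$, then $x_0$ is an interior point of $W$, so it is a local maximum of $f^+-g^+$ or $f^--g^-$.

We claim that $\mu(x_0)=0$ is impossible. In that case one front has zero width at $x_0$, so its two gradients agree there. Thus $G$ and one of the functions $f^\pm-g^\pm$, call it $F$, have the same value $\lambda$ and the same gradient $q$ at $x_0$. By general position $q\ne0$. Start at a point of $W$ very close to $x_0$ and move in the direction $q$. Since $G$ increases, we remain in $W$ as long as we remain in $U\cap U'$. If we reach an edge, then $\Phi=G>\lambda$ there. Otherwise we travel a fixed small distance, after which $\Phi\ge F>\lambda$. Both alternatives contradict $\Phi\le\lambda$ on $W$.

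Suppose now that $\Phi<\lambda$ on $\overline W$. Then $\mu>0$ on $\overline W$, so $\overline W$ avoids the edges, and $G=\lambda$ on its frontier in $D$. Near a frontier point which is regular for $G$, or critical with at least two positive eigenvalues, the set $\{G>\lambda\}$ is connected and has closure $\{G\ge\lambda\}$. In the critical case this follows from the Morse lemma. A local maximum of $G$ cannot be a frontier point.

So if no frontier point has exactly one positive eigenvalue, $\overline W$ is open and closed in $\{G\ge\lambda\}$. For $\lambda'$ slightly less than $\lambda$, all $\lambda'$-accessible points then lie in a small neighbourhood of $\overline W$, where $\Phi<\lambda'$. This contradicts the definition of $d_e$.
\end{proof}

\subsection{Contraction}

For small $v\in\C^n$ let $\tau_v$ be the time-one map of a Hamiltonian of size $O(|v|)$ in $C^3$, chosen to equal translation by $v$ over each $D$. It changes the angle of any Lagrangian plane by $O(|v|)$. By Lemma \ref{lem:dbasic}(b) it changes $d$ by $O(|v|)$. For given $L,L'$, Sard's theorem shows that $L$ and $\tau_vL'$ are in general position for almost every $v$.

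\begin{theorem}\label{thm:contract}
If $\bL_t,\bL'_t$ are Joyce flows of the same class, then $d(\bL_t,\bL_t')$ is non-increasing. In particular a Joyce flow is determined by its initial brane.
\end{theorem}

\begin{proof}
General position of $L_t$ and $\tau_vL_t'$ is an open condition in $(t,v)$ for $t>0$. By Fubini's theorem, for almost every $v$ it holds at almost every $t$. Fix such a $v$. The function $d(t)=d(\bL_t,\tau_v\bL'_t)$ is Lipschitz, and the potential of $\tau_v\bL'_t$ evolves by its angle up to an error $O(|v|)$.

Let $t$ be a time of general position at which $d$ is differentiable. If $d(t)=w(x,t)$ for some $x\in\Sigma^\circ$, then $w(x,\cdot)$ touches $d$ from below. Hence $d'(t)=\partial_tw\le C|v|$ by Lemma \ref{lem:index}.

Otherwise Lemma \ref{lem:index}(b) applies at all nearby times. The finitely many transverse intersection points move smoothly. Along some sequence $t_j\to t$ the same one of them realises $d(t_j)$, so $d'(t)$ is the derivative of its critical value. This derivative is $\theta-\theta'+O(|v|)\le C|v|$.

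Integrating and letting $v\to0$ gives monotonicity. Uniqueness follows from Lemma \ref{lem:dbasic}(a).
\end{proof}

\subsection{Uniqueness of special Lagrangians}

The next statement allows the valuations to diverge.

\begin{proposition}\label{prop:static}
Let $\bL^i,\bL'^i$ be sequences of branes whose classes differ by $o(1)$. Suppose the underlying Lagrangians converge to special Lagrangians $L,L'$ with the same constant angle $\phi$. Then $L=L'$.
\end{proposition}

\begin{proof}
We argue by induction on the number of arrows. Only the graphical property is used over $\Sigma^\circ$ in this section. So an arrow which is closed for both $L$ and $L'$ may be unmarked, and the induction hypothesis applied to the connected components of what remains. We may therefore assume that there is no such arrow.

Let $w_v^i$ be the difference of the potentials at a base point of $\Sigma_v$. Then
\[
c_e^i-c_e'^i=w^i_{e^+}-w^i_{e^-}+O(1).
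\]
Pass to a subsequence so that each $w_v^i-\max_{v'}w^i_{v'}$ is bounded or tends to $-\infty$. Let $S$ be the set of $v$ for which it is bounded. Arrows entering $S$ are closed for $L$, and arrows leaving $S$ are closed for $L'$. By Lemma \ref{lem:bal}, $\Im(e^{-i\phi}Z(S))$ is both nonnegative and nonpositive. So all these arrows are closed for both Lagrangians, and hence $S=V$.

If $c_e^i$ were unbounded, so would $c_e'^i$ be, and $e$ would be closed for both. Thus the valuations are bounded. In the limit we obtain branes $\bL,\bL'$ of the same class.

Deform $\bL'$ for a short time $s$ by the vector field $-J\nabla h$, where $h=\frac12|z|^2$ over each $D$. The first variation of the angle is $-\tr_{L'}\operatorname{Hess}h$, which is negative over $D$. Now apply $\tau_v$, for generic $v$ with $|v|\ll s$. The resulting brane has $\theta'<\phi$ over $D$, so case (b) of Lemma \ref{lem:index} cannot occur. Letting $s\to0$ gives $d(\bL,\bL')=\max_{\Sigma^\circ}w$.

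Thus $w$ has a local maximum. Since $\theta=\theta'$, it solves a linear elliptic equation with no zeroth order term. By the strong maximum principle it is constant near this point. By unique continuation, the smooth immersions $L$ and $L'$ have a connected component in common. Any arrow joining this component to the rest would be closed for both, so it is the whole of $L$ and of $L'$.
\end{proof}

\section{Control of the necks}\label{sec:apriori}

A \emph{standard flow} is a continuous family of standard Lagrangians $L_t$, $t\in[0,T]$, with two properties. It is a smooth mean curvature flow away from the nodes. Outside a countable closed set of times, it is a smooth flow of compact immersed Lagrangians.

For smooth $\chi$ and continuous $F$, the integrals $\int_{L_t}\chi F(\theta)$ are continuous in $t$. So the usual evolution identities for these integrals hold in integrated form across the exceptional times. In particular $L_t$ is a Brakke flow, $\iint|H|^2\le\operatorname{Vol}(L_0)$, and $\sup|\theta|$ is non-increasing.

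\begin{proposition}\label{prop:apriori}
For every $\eta>0$ there is $\delta=\delta(\eta)>0$ with the following property. Let $L_t$ be a standard flow for a $\delta$-close structure, with $L_0$ being $\delta$-standard. Suppose either that $T\le1$, or that each $L_t$ supports a brane whose class is within $\delta$ of the class of a brane on $L_0$. Then every $L_t$ is $\eta$-standard.
\end{proposition}

Below, $L^i_t$ denotes a sequence of standard flows whose structures converge to $(J_0,\Omega_0)$ and which have $\sup|\theta|\to0$.

\subsection{Compactness}

\begin{lemma}\label{lem:cpt}
Rescale $L^i_t$ by factors $r_i^{-1}\ge1$ about arbitrary points, and choose times $t_i$. Along a subsequence, the rescaled slices at all times $t_i+O(r_i^2)$ converge to one and the same special Lagrangian of phase $0$, which may be empty or have nodes.
\end{lemma}

\begin{proof}
Definition \ref{def:std} gives subsequential convergence of slices, in $C^2$ away from the nodes of the limit. For a cutoff function $\chi$,
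\[
\frac d{dt}\int\chi^2\theta^2\le-\int\chi^2|H|^2+C\sup\theta^2\int|D\chi|^2 .
\]
So $\iint|H|^2\to0$ locally after rescaling. Since $\frac d{dt}\int\chi=\int\big(\langle D\chi,H\rangle-\chi|H|^2\big)$, the limit does not depend on the time.
\end{proof}

\begin{lemma}\label{lem:slow}
If the structure is close enough to $(J_0,\Omega_0)$ and $\sup|\theta|$ is small enough, then every standard flow satisfies
\begin{gather}
|z_e(t')-z_e(t)|+\ell_e(t')\le C\big(\ell_e(t)+|t-t'|^{1/2}\big),\label{eq:slow}\\
|\nabla^kA|\le C_k\min(\varrho,\sqrt t)^{-k-1}.\label{eq:curv}
\end{gather}
If $L_0$ is $(k+3)^{-1}$-standard, then $\sqrt t$ may be omitted from \eqref{eq:curv}.
\end{lemma}

\begin{proof}
If \eqref{eq:slow} failed for every choice of constants, we would rescale a sequence of counterexamples about $z_e(t)$ by $\ell_e(t)+|t-t'|^{1/2}$. The limit at time $t$ contains a neck or a node. The limit at time $t'$ is a plane or empty. This contradicts Lemma \ref{lem:cpt}.

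By \eqref{eq:slow}, $\varrho$ changes by a bounded factor on parabolic balls of radius a small multiple of $\varrho$. Since $|A|\le C/\varrho$, the local derivative estimates \cite{Eck} give the rest.
\end{proof}

While $e$ is closed, each of its sheets is a graph with small gradient, and so satisfies interior estimates separately, also across the node. Consequently a smooth standard flow can become singular only when $\ell_e\to0$ at an open arrow. By Lemma \ref{lem:slow} it then converges to a standard Lagrangian, smoothly away from the new nodes.

\subsection{The planes do not rotate}

\begin{lemma}\label{lem:drift}
Let $z_i=z_e(t_i)\to0$. Let $r_i\le s_i\to0$ satisfy $s_i^2\le t_i$ and $\ell_e(t_i)/r_i\to0$. If $r_i^{-1}(L^i_{t_i}-z_i)$ and $s_i^{-1}(L^i_{t_i}-z_i)$ converge, then their limits are equal.
\end{lemma}

\begin{proof}
At any scales between $r_i$ and $s_i$, a limit consists of two entire minimal graphs through the origin with small Lipschitz constant. By Allard's theorem it is a pair of planes, and they have phase $0$.

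Apply a linear symplectic map, tending to the identity, which makes the structure standard at $z_i$. Drop the index $i$, and for $r=e^{-\tau/2}\in[r_i,s_i]$ put
\[
M_\tau=r^{-1}(L_{t_i-r^2}-z_i).
\]
By Lemma \ref{lem:cpt}, these slices are uniformly close to pairs of planes. At the two ends of the interval they converge to the two limits in the statement.

Let $R$ be a large fixed multiple of the sum of the scale of the neck of $M_\tau$ and the distance of its centre from $0$. Then $R\to0$ uniformly. Outside $B_R$, $M_\tau$ consists of graphs $w^\pm$ over $P_e^\pm$ with $|w^\pm|\le C\eta_0|x|$ and $|Dw^\pm|\le C\eta_0$. Also $|H|\le1$ for $|z|\ge\frac14$.

Integrals are over $M_\tau$, with a cutoff at the boundary of the chart. Set
\[
\rho=(4\pi)^{-n/2}e^{-|z|^2/4},\qquad \mathcal V=H+\tfrac12z^\perp,\qquad \cD=\int\rho\,(|H|^2+|z^\perp|^2).
\]
The rescaled metric differs from the Euclidean one by $O(r|z|)$ and has derivative $O(r)$. So the first variation formula and Huisken's formula \cite{Hui} take the form
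\begin{align}
\int\operatorname{div}_M(\rho Y)+\rho\langle H,Y\rangle&=O(r+r\cD),\label{eq:fv}\\
\frac d{d\tau}\int\rho f&=\int\rho\,\big(\mathcal Pf-f|\mathcal V|^2\big)+O(r+r\cD).\label{eq:hui}
\end{align}
Here $Y$ is a $C^1$ vector field of polynomial growth. For a $C^2$ function $f$ on $\C^n$ of polynomial growth, $\mathcal Pf=\frac12\langle Df,z\rangle-\tr_MD^2f$. For $f=\theta^2$ we have $\mathcal Pf=-2|H|^2$.

\smallskip
\emph{Step 1: the total dissipation is small.} Take $f=1+\theta^2$ in \eqref{eq:hui}. The right side is at most $-c\cD+Cr$, and $\int\rho f=2+o(1)$ at both ends. Hence
\begin{equation}\label{eq:diss}
\int(\cD+r)\,d\tau=o(1).
\end{equation}

\emph{Step 2: reference planes.} Let $R_0$ be a large dimensional constant, and put $\mathcal A=\{\frac12<|x|<2R_0\}$ and $\mathcal A'=\{1<|x|<2\}$. Suppose $Dw$ is symmetric, and let $Bx$ be the $L^2(\mathcal A)$-projection of $w$ onto the symmetric linear maps. Then
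\begin{equation}\label{eq:poinc}
\|w-Bx\|_{L^2(\mathcal A)}\le C\big(\|w-x\cdot Dw\|_{L^2(\mathcal A)}+\|\Delta w\|_{L^2(\mathcal A')}\big).
\end{equation}
Indeed, a normalised sequence of counterexamples subconverges in $L^2$ on a smaller annulus by elliptic estimates, and then on $\mathcal A$ by radial integration. The limit is homogeneous of degree one and harmonic, hence linear, which is a contradiction.

For $w=w^\pm$ we have $|w-x\cdot Dw|\le C|z^\perp|$ and $a^{jk}\partial_{jk}w=O(|H|+r)$, where $a^{jk}=\delta^{jk}+O(\eta_0)$. The interior $W^{2,2}$ estimate, applied to $w-Bx$, gives
\[
\|\Delta w\|_{L^2(\mathcal A')}\le C(\cD+r)^{1/2}+C\eta_0\|w-Bx\|_{L^2(\mathcal A)}.
\]
These constants do not depend on $\eta_0$, so the last term can be absorbed in \eqref{eq:poinc}.

Let $\Pi^\pm(\tau)$ be the Lagrangian planes given by the graphs of $B^\pm$. Since $\partial_\tau w=O(|\mathcal V|+r)$ on $\mathcal A$, we conclude that
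\begin{equation}\label{eq:planes}
\|w^\pm-B^\pm x\|^2_{L^2(\mathcal A)}+|\partial_\tau\Pi^\pm|^2\le C(\cD+r).
\end{equation}

\emph{Step 3: weighted estimates.} Let $y^\pm$ be the component of $z$ normal to $\Pi^\pm$. The function $h=|y^+||y^-|/|z|$ is Lipschitz, homogeneous of degree one, and comparable to the distance to $\Pi^+\cup\Pi^-$. Put $\cE=\int\rho(1+|z|^4)h^2$. Taking $Y=\psi(|z|)h^2z$ in \eqref{eq:fv} gives
\[
\int\rho h^2\Big[(n+2)\psi+\Big(\frac{\psi'}{|z|}-\frac\psi2\Big)|z^\top|^2\Big]
=\int\rho\psi\big[\langle Dh^2,z^\perp\rangle-h^2\langle H,z^\perp\rangle\big]+O(r+r\cD).
\]
Choose $\psi=1$ for $|z|\le1$ and $\psi=-|z|^2$ for $|z|\ge R_0$. The bracket on the left is at least $1$ in the first region and at least $|z|^4/8$ in the second. The region between them is controlled by \eqref{eq:planes}.

On the right, the first term is absorbed by Cauchy--Schwarz. The second is $O(\cD)$ for $|z|\le R_0$. For $|z|\ge R_0$ its integrand is at most $\rho|z|^3h^2$, which is also absorbed. Thus $\cE\le C(\cD+r)$.

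Moreover $R^{n+2}\le C\cE$. To see this, dilate so that $R=1$. The possible configurations then form a compact family, and none of them lies in $\Pi^+\cup\Pi^-$ on $B_2$.

Fix $\Pi=\Pi^+$; the other plane is treated in the same way. Write $z=x+iy$ with $x,y\in\Pi$. Let $\zeta$ be a cutoff depending on $|y|/|z|$, equal to $1$ on a fixed cone about $\Pi$ and supported away from $\Pi^-$. On $M_\tau\setminus B_R$ it equals $1$ on the $+$ sheet and $0$ on the other. Taking $Y=\zeta^2|z|^2\,iy$ in \eqref{eq:fv} and using Cauchy--Schwarz, we get $\int\rho\zeta^2|z|^2|\nabla y|^2\le C(\cE+\cD+r)$. Altogether,
\begin{equation}\label{eq:quad}
\cE+R^{n+2}+\int\rho\zeta^2|z|^2|\nabla y|^2\le C(\cD+r).
\end{equation}
We write $\equiv$ for equality up to $O(\cD+r)$.

\smallskip
\emph{Step 4: an almost conserved integral.} Let $K$ be a trace-free symmetric matrix and $q=\frac12\langle Kx,x\rangle$. Put $\delta_b=\partial_b-x_b/2$ and $\cL=\delta_b\partial_b$, summing over repeated indices. Let $\chi$ be a radial cutoff equal to $1$ near $0$, and define
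\[
\Gamma_{ab}=\tfrac1n\chi\,(x_a\partial_bq-x_b\partial_aq),\qquad W_a=\partial_aq+\delta_b\Gamma_{ab}.
\]
Near $0$ we have $\partial_b\Gamma_{ab}=-\partial_aq$, so $W=O(|x|^3)$. Also $\cL\Gamma=-\Gamma=O(|x|^2)$ near $0$. For large $|x|$ we have $W=Kx$. The identities $(\cL+\frac12)\delta_b=\delta_b\cL$ and $(\cL+\frac12)\partial_aq=0$ give
\begin{equation}\label{eq:W}
(\cL+\tfrac12)W_a=\delta_b\cL\Gamma_{ab}.
\end{equation}

Set $f=\zeta\,y_aW_a(x)$ and $F(\tau,\Pi)=\int\rho f$. We claim that $\partial_\tau F\equiv0$ when $\Pi$ is held fixed.

Since $|f|+|z||Df|+|z|^2|D^2f|\le C|z|^4$ near $0$, the ball $B_R$ contributes $O(R^{n+2}+\cD)$ to \eqref{eq:hui}. For $|z|\ge1$ we have $|f||\mathcal V|^2\le Ch|z|^2|\mathcal V|$, so $\int\rho f|\mathcal V|^2\equiv0$. Next, $\langle\nabla x_a,\nabla x_b\rangle=\delta_{ab}+O(|\nabla y|^2)$. The matrix $T_{ab}=\langle\nabla y_a,\nabla x_b\rangle$ is symmetric, because $M_\tau$ is Lagrangian. So \eqref{eq:hui} and \eqref{eq:quad} give
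\begin{equation}\label{eq:F1}
\partial_\tau F\equiv\int\rho\zeta\Big[y_a\big(\tfrac12W_a+\tfrac12x\cdot DW_a-\Delta W_a\big)-2T_{ab}\partial_bW_a\Big].
\end{equation}
The tensor $\Psi_{ab}=2\partial_bW_a-\cL\Gamma_{ab}$ is bounded, and $|\Psi|\le C|x|^2$, $|D\Psi|\le C|x|$. Apply \eqref{eq:fv} to the vector field parallel to $\Pi$ with components $Y_b=\zeta y_a\Psi_{ab}$. The error terms are again bounded by \eqref{eq:quad}, and we obtain
\begin{equation}\label{eq:F2}
0\equiv\int\rho\zeta\,\big[T_{ab}\Psi_{ab}+y_a\delta_b\Psi_{ab}\big].
\end{equation}
Add \eqref{eq:F1} and \eqref{eq:F2}. The terms containing $T$ cancel, since $\Gamma$ is antisymmetric. The remaining integrand is $\rho\zeta y_a[(\cL+\frac12)W_a-\delta_b\cL\Gamma_{ab}]$, which vanishes by \eqref{eq:W}. This proves the claim.

\smallskip
\emph{Step 5: conclusion.} A tangent vector to the Lagrangian Grassmannian at $\Pi$ is a symmetric matrix $B$. Multiplication by $e^{is}$ corresponds to $B=\mathrm{Id}$. Let $\Xi$ be a smooth function on the Grassmannian which is invariant under this circle action. Then $d\Xi_\Pi(B)=2\tr(KB)$ for a trace-free $K=K(\Pi)$. Use this $K$ to define $F(\tau,\Pi)$.

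When $\Pi$ varies in the direction $B$, the variation of $f$ outside $B_R$ is $-\zeta\langle Bx,W\rangle$, plus a term bounded by $C|B|\,h(1+|z|)$. Inside $B_R$ it is $O(|B||z|^4)$. Writing the $+$ sheet as a graph over $\Pi$, we have
\[
\int_{M_\tau}\rho\zeta\langle Bx,W\rangle=\int_\Pi\rho\,\langle Bx,W\rangle+O\big(|B|(\cD+r)^{1/2}\big).
\]
Here we used \eqref{eq:quad}, that the area element is $1+O(|\nabla y|^2)$, and that $0\le\rho(x)-\rho(z)\le\rho(x)|y|$. The integral over $\Pi$ equals $2\tr(KB)$, since $\delta_b\Gamma_{ab}$ is orthogonal to gradients.

Combining this with \eqref{eq:planes} and Step 4,
\[
\frac d{d\tau}\Big(\Xi(\Pi(\tau))+F(\tau,\Pi(\tau))\Big)=O(\cD+r).
\]
At both ends of the interval $F=o(1)$. By \eqref{eq:diss}, $\Xi$ takes the same value on the two limiting planes, for every $\Xi$. They therefore differ by a scalar $e^{is}$. Both are close to $P_e^+$ and have phase $0$, so they coincide.
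\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

Take flows $L^i_t$ satisfying the hypotheses with $\delta_i\to0$, and arbitrary times $t_i$. Then $\sup|\theta|\to0$. It suffices to show that a subsequence of $L^i_{t_i}$ is $o(1)$-standard. Fix $e$, and write $z_i,\ell_i$ for the centre and scale at time $t_i$.

\emph{The unit scale.} By Lemma \ref{lem:cpt}, $L^i_{t_i}$ subconverges to a special Lagrangian of phase $0$. If $t_i\le1$, this is the limit of $L^i_0$, namely $\Sigma$. Otherwise, $L^i_{t_i}$ supports a brane whose class is within $o(1)$ of that of a brane on $\Sigma$. The limit is then $\Sigma$ by Proposition \ref{prop:static}. So the Hausdorff distance from $L^i_{t_i}$ to $\Sigma$ is at most some $\epsilon_i\to0$, and $z_i,\ell_i\to0$.

\emph{Intermediate scales.} Let $r_i\to0$ with $\ell_i/r_i\to0$. We claim that $r_i^{-1}(L^i_{t_i}-z_i)\to P_e^+\cup P_e^-$. This is clear if $r_i\ge\sqrt{\epsilon_i}$. If $r_i\ge\sqrt{t_i}$, then by Lemma \ref{lem:cpt} any limit is also a limit of rescalings of $L^i_0$. It is a pair of planes and $L_0^i$ is $\delta_i$-standard, so the claim holds again. In the remaining case apply Lemma \ref{lem:drift} with $s_i=\min(\sqrt{\epsilon_i},\sqrt{t_i})$.

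\emph{The scale of the neck.} If $\ell_i>0$, then $\ell_i^{-1}(L^i_{t_i}-z_i)$ subconverges to an exact special Lagrangian which is a small graph over $N_e$. By the previous paragraph and a diagonal argument, its tangent cone at infinity is $P_e^+\cup P_e^-$. By Theorem \ref{thm:IJO} it equals $a+\lambda N_e$ for some $a\in\C^n$ and $\lambda>0$. Replace the centre by $z_i+\ell_ia$ and the scale by $\lambda\ell_i$.

Now rescale about any sequence of points of $L^i_{t_i}$, other than nodes, by the value of $\varrho$ there. One of the three cases applies along a subsequence, and shows that $L^i_{t_i}$ and its model have the same limit. By Lemma \ref{lem:slow} the convergence is smooth near the chosen points. Hence $L^i_{t_i}$ is $o(1)$-standard. \qed

\section{Flow through singularities}

All flows in this section have angle so small that Lemma \ref{lem:slow} applies and $|\theta|\le\frac12$.

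\subsection{Opening a neck}

\begin{lemma}\label{lem:tangent}
Consider a standard flow, or a limit of rescalings of such flows. At a node at a time later than the initial time, every tangent flow is a static pair of planes.
\end{lemma}

\begin{proof}
A tangent flow is self-shrinking. By \eqref{eq:slow} its slices are small graphs over $z+\ell N_e$ for some $z$ and $\ell\ge0$. If $\ell=0$, each sheet is separately a shrinker, and is smooth by Allard's theorem. On a smooth shrinker with bounded angle we have $\Delta\theta=\frac12\langle z,\nabla\theta\rangle$, so $\int\rho|\nabla\theta|^2=0$. Thus $H=z^\perp=0$, and each smooth component is a plane. In particular $\ell=0$.
\end{proof}

Let $T^\pm$ be Lagrangian planes near $P_e^\pm$ with $\theta^->\theta^+$. Let $Y$ be the expander for which $\sqrt t\,Y$ is a mean curvature flow emerging from $T^+\cup T^-$. We write $0\cdot Y=T^+\cup T^-$. The last step of the next proof follows the use of Liouville primitives in \cite{Nev1,LSS}.

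\begin{lemma}\label{lem:nopinch}
Let $L^j_t$ be standard flows on $[0,t_j]$, with $t_j\to0$ and $e$ open for $0<t<t_j$. Suppose that $t_j^{-1/2}(L^j_0-z_e(0))$ converges to $\sqrt a\,Y$ for some $a\ge0$. Then $\liminf\ell_e(t_j)/\sqrt{t_j}>0$.
\end{lemma}

\begin{proof}
Otherwise the rescaled flows subconverge to a Brakke flow $M_t$ \cite{Ilm}, $0\le t\le1$, with a node $z_*$ at time $1$. Extend it by $M_t=\sqrt{t+a}\,Y$ for $-a\le t\le0$.

The Gaussian density at $(z_*,1)$ is $2$ by Lemma \ref{lem:tangent}. Every Gaussian area of $M_{-a}=T^+\cup T^-$ is at most $2$. So equality holds in Huisken's formula, and $M_t$ agrees with its tangent flow, a static pair of planes. This forces $a=0$ and $M_t=T^+\cup T^-$.

The rescaled fronts subconverge to functions with $\partial_tf^\pm=\theta^\pm$ away from the origin. The approximating necks are open and shrink to the origin, so the limiting width vanishes there at every time. Hence $\theta^+=\theta^-$, a contradiction.
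\end{proof}

Put $\delta_1=\delta(\eta_0/2)$, as in Proposition \ref{prop:apriori}, decreased if necessary so that our assumptions on the angle hold.

\begin{proposition}\label{prop:restart}
There is $\eta_1\in(0,\eta_0/2)$ with the following property. Let $L$ be $\eta_1$-standard for an $\eta_1$-close structure. Let $O$ be a set of closed arrows at which both sheets are smooth and $\theta^->\theta^+$. Then there is a standard flow starting at $L$ and smooth for small $t>0$. Its open arrows are those of $L$ together with those in $O$.
\end{proposition}

\begin{proof}
As in \cite{BM}, we approximate $L$ by smooth immersions $L^j$. At a node where the sheets are not smooth, write them as gradient graphs over $z_e+P_e^\pm$. Cut off the two potentials at distance about $1/j$ from the node.

At $e\in O$, use linear Darboux coordinates in which the structure is standard at the node. Insert $j^{-1}Y$, where $Y$ is the expander asymptotic to the tangent planes, and interpolate the potentials at radius $j^{-1/2}$. If $\eta_1$ is small, Lemma \ref{lem:exp} shows that $L^j$ is $\delta_1$-standard for large $j$.

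By Proposition \ref{prop:apriori} and continuity, the smooth flow from $L^j$ stays $\eta_0/2$-standard until time $1$ or until a neck pinches. By \eqref{eq:slow}, the necks of $L$ keep a definite size for a definite time.

For $e\in O$ we claim that $\ell_e(t)\ge c\sqrt t$ for small $t$ and large $j$, as long as the flow is smooth. Otherwise there are times $t_j\to0$ with $\ell_e(t_j)/\sqrt{t_j}\to0$. By \eqref{eq:slow}, $j^{-1}=O(\sqrt{t_j})$. So the initial data, rescaled by $\sqrt{t_j}$, subconverge to $\sqrt a\,Y$ for some $a\ge0$. This contradicts Lemma \ref{lem:nopinch}.

The flows therefore exist for a uniform time. By Lemma \ref{lem:slow} and the interior estimates for closed sheets, they subconverge to the required flow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Parts (b) and (c) follow from Theorem \ref{thm:contract}. For (a), choose $\delta\le\eta_1$ with $\delta\le\delta(\min(\eta,\eta_1))$.

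An \emph{$\epsilon$-flow} on $[0,T]$ is a standard flow with valuations, starting at $\bL$, which obeys the rules of a Joyce flow with one exception. The valuations at nodes may jump upwards, immediately after countably many times, by a total amount at most $\epsilon T$. Its class changes by at most $C\epsilon T$. We consider only $T\le T_\epsilon=\delta/(C\epsilon)$. By Proposition \ref{prop:apriori}, every slice is then $\min(\eta,\eta_1)$-standard. In particular a smooth continuation cannot leave the standard class, and Proposition \ref{prop:restart} can be applied at any time.

\begin{lemma}\label{lem:step}
An $\epsilon$-flow on $[0,T]$, with $0\le T<T_\epsilon$, extends to an $\epsilon$-flow on a longer interval.
\end{lemma}

\begin{proof}
Choose $\sigma_j\to0$ such that, at each critical node of $\bL_T$, the rescalings of $L_T$ by $\sigma_j^{-1/2}$ converge to a pair of planes $T_e^\pm$. For $T=0$ this is possible because $L$ is smoothly immersed. For $T>0$ it follows from Lemma \ref{lem:tangent}, since by \eqref{eq:curv} the convergence to a tangent flow is smooth up to the final time away from the origin. Let $\gamma_e=\theta(T_e^-)-\theta(T_e^+)$.

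Add $\epsilon'\sigma_j$ to the valuation of each critical node, where $\epsilon'$ is $\epsilon$ divided by the number of arrows. Continue the flow by Proposition \ref{prop:restart} with $O=\emptyset$, and evolve the potentials by $\partial_tu=\theta$. Whenever a valuation reaches $0$ with $\theta^->\theta^+$ at the node, open that neck by Proposition \ref{prop:restart}. Since the valuation vanishes at that moment, the normalisation of the front is preserved.

We show that for large $j$ this procedure runs until time $T+\sigma_j$. An arrow which is not critical at time $T$ stays so for a definite time, by \eqref{eq:slow} and the bound $|c_e'|\le1$.

Consider a critical arrow $e$, and rescale parabolically by $\sqrt{\sigma_j}$. While $e$ is closed, each sheet converges to a flow of Lipschitz graphs starting from $T_e^\pm$. Such a flow stays in that plane, so it is static. The convergence is smooth for positive rescaled time $s$, and
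\[
c_e(T+s\sigma_j)/\sigma_j\to\epsilon'-\gamma_es .
\]
So for large $j$ the valuation can reach $0$ only if $\gamma_e>0$, and only at rescaled time close to $\epsilon'/\gamma_e$. Then $\theta^->\theta^+$ at the node, and the neck is opened.

Suppose that it pinches again after a further time $t_j\le\sigma_j$, for infinitely many $j$. The sheets at the opening time, rescaled about their node by $\sqrt{t_j}$, converge to $T_e^\pm$. This contradicts Lemma \ref{lem:nopinch} with $a=0$.

The new jumps total at most $\epsilon\sigma_j$, so we have an $\epsilon$-flow on $[0,T+\sigma_j]$.
\end{proof}

Order the $\epsilon$-flows by extension. The union of a chain extends to the closure of its time interval. Indeed, the Lagrangians converge by Lemma \ref{lem:slow}. The valuations converge because $|\partial_tu|$ is bounded and the jumps are summable. The exceptional times still form a countable closed set. By Zorn's lemma and Lemma \ref{lem:step}, there is an $\epsilon$-flow on $[0,T_\epsilon]$.

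Take $C\epsilon_j=\delta j^{-2}$, and carry out this construction only up to time $j\le T_{\epsilon_j}$. The jumps then total at most $\epsilon_jj\to0$. By Lemma \ref{lem:slow} and the bound on $\partial_tu$, a subsequence converges locally uniformly in time to a continuous family of $\eta$-standard branes $\bL_t$, $t\ge0$, of constant class.

The convergence is smooth away from the nodes of the limit, by \eqref{eq:curv}. If $c_e(t)>0$, then $e$ is closed in the approximating flows on a fixed interval about $t$. So the sheets also converge smoothly at that node. Thus $\bL_t$ is a Joyce flow. \qed

\smallskip
By construction, this flow satisfies \eqref{eq:slow} and \eqref{eq:curv}. By Fatou's lemma, $\int_0^\infty\!\int|H|^2<\infty$ on its smooth part.

\section{Long-time behaviour}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal W$ be the set of Hausdorff limits of $L_{t_j}$ with $t_j\to\infty$. It is nonempty, compact and connected. By \eqref{eq:curv} and the integrability of $|H|^2$, every $L\in\mathcal W$ has $H=0$ away from its nodes, and the convergence is smooth there. So $L$ is a union of smoothly immersed special Lagrangians.

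The angle $\phi_v$ of $L$ over $\Sigma_v$ is one of the finitely many numbers $\phi(S)$, $S\subset V$. It depends continuously on $L$, so it is constant on $\mathcal W$.

Let $u_v(t)$ be the potential at a base point of $\Sigma_v\cap\Sigma^\circ$. Then $u_v'(t)\to\phi_v$, and
\begin{equation}\label{eq:cu}
0\le c_e(t)=u_{e^+}(t)-u_{e^-}(t)+O(1).
\end{equation}
Hence $\phi_{e^+}\ge\phi_{e^-}$ for every arrow. If the inequality is strict, then $c_e\to\infty$, so $e$ is closed for all large $t$.

Let $V_1,\dots,V_m$ be the level sets of $v\mapsto\phi_v$, in decreasing order. We have just shown that each $V_1\cup\dots\cup V_k$ is saturated. By Lemma \ref{lem:bal}, the common angle on $V_k$ is $\phi(V_k)$. If $S$ is saturated in $V_k$, no open arrow of $L$ leaves $S$, and the same lemma gives $\phi(S)\le\phi(V_k)$. So the $V_k$ are the Harder--Narasimhan factors.

Unmark the arrows between different factors. On each connected piece of each $V_k$, apply Proposition \ref{prop:static} to two sequences of times. Since the class is constant, $\mathcal W$ is a single point. The bound on area ratios upgrades the convergence to convergence of currents, which proves (a). The same argument, applied to two flows of the same class, proves (b).

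For (c), suppose the valuations are unbounded along some $t_j\to\infty$. Pass to a subsequence so that each $u_v-\max_{v'}u_{v'}$ is bounded or tends to $-\infty$. Let $S$ be the set of $v$ for which it is bounded. By \eqref{eq:cu}, $S$ is a proper subset, no arrow leaves $S$, and every arrow entering $S$ is closed in the limit. Lemma \ref{lem:bal} gives $\phi(S)=\phi(V)$, which contradicts stability. So the valuations are bounded. Any subsequential limit of them makes the limit a brane of the same class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Lemma \ref{lem:bal}, applied to $L_*$, shows that $V$ is semistable and that $L_*$ has angle $\phi(V)$. So $m=1$ in Theorem \ref{thm:B}, and the limit has the same angle as $L_*$. By Proposition \ref{prop:static} it equals $L_*$. If $L_*$ has no nodes, the scales $\ell_e(t)$ are bounded below for large $t$. Then \eqref{eq:curv} gives smooth convergence.
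\end{proof}

\end{document}
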